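# Bogoliubov's S Matrix in P(φ)₂ Quantum Field Theory: Adiabatic Convergence Beyond Perturbation Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** The S matrix of a quantum field theory is customarily defined by switching the interaction on and off slowly. For local relativistic interactions this definition has been justified only order by order in the coupling constant. We justify it nonperturbatively for all weakly coupled $P(\phi)_2$ models. The interaction is multiplied by $\chi(\epsilon t)h(\epsilon x)$, and the phases acquired by the vacuum and by single particles are removed from Bogoliubov's S matrix. The resulting operator converges weakly, as $\epsilon\to0$, to the Haag–Ruelle S matrix, for all energies and particle numbers. The Gell-Mann–Low formula holds as well, with an error smaller than any power of $\epsilon$. The proof rests on the fact that the interacting state forgets its time cutoff, so that a long switching process can be exchanged for a short one.

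## 1 Introduction

Quantum Field Theory has two definitions of the scattering matrix. In the first one, which underlies the Feynman rules, the interaction is multiplied by a function $g$ of compact support. One obtains an operator $S(g)$ on the Fock space of the free field and then takes the *adiabatic limit* $g\to1$ [GL, BS]. In the second one, due to Haag and Ruelle, nothing is switched off, and scattering states are built on the interacting vacuum [He, Ar]. The two definitions are expected to agree, although by Haag's theorem they refer to inequivalent representations of the observables.

In perturbation theory the matter is well understood. For massive models, Epstein and Glaser proved the convergence of the Green functions (*weak adiabatic limit*) [EG1] and of the S matrix (*strong adiabatic limit*) [EG2]. See [Du] for the weak limit in massless models. Likhachev, Tyupkin and Schwarz found that mass counterterms can be traded for one-particle phase factors [LTS]. Their formula was recently revisited in [Sc2], in perturbation theory and in the absence of ultraviolet divergences. The book [Sc1] contains an axiomatic version, whose hypotheses have not, as far as we know, been verified for a local interacting model.

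Much less is known beyond perturbation theory. The weakly coupled $P(\phi)_2$ models have a Haag–Ruelle S matrix $S_{\rm HR}$ [GJS], which differs from the identity [OS, EEF], but it is obtained by Euclidean methods. The operators $S(g)$ of these models were studied in [WMB, Sl] at fixed $g$, and the adiabatic limit was left open. Equilibrium states of the massive sine-Gordon model are constructed in [BPR], without taking a limit of $S(g)$.

General adiabatic theorems do not fill this gap. The Gell-Mann–Low theorem for isolated eigenvalues [NR] is not uniform in the volume. The many-body theorems [BDF, HT, GLMP] are uniform, but they concern ground states or low temperature states of lattice systems with bounded interactions.

In this paper we prove that in the weakly coupled $P(\phi)_2$ models, for $g_\epsilon(t,x)=\chi(\epsilon t)h(\epsilon x)$,

$$\operatorname*{w-lim}_{\epsilon\to0}\ \frac{\Gamma(e^{i\varphi_+/\epsilon})\,S(g_\epsilon)\,\Gamma(e^{i\varphi_-/\epsilon})}{\langle\Omega_0,S(g_\epsilon)\Omega_0\rangle}=S_{\rm HR}. \tag{1.1}$$

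Here $\Omega_0$ is the Fock vacuum, $\Gamma$ denotes second quantization, and $\varphi_\pm$ are the explicit one-particle phases (3.4). To our knowledge, this is the first nonperturbative strong adiabatic limit in an interacting local relativistic theory.

Our strategy has a parallel in the work of Doplicher, Morsella and Pinamonti on perturbative fields on Quantum Spacetime [DMP], which builds on [FL]. They use temporal factorization to modify the time cutoff. At fixed spatial cutoff, they identify the state produced by switching on the interaction in the remote past with a limit of equilibrium states, in which the time cutoff plays no role. A short time cutoff can then be used, and clustering removes the spatial one. Here the independence of the time cutoff is quantitative and nonperturbative, and we apply it while the coupling is still changing.

There are three steps.

1. In a volume $L$, the interaction is bounded relative to the excitation energy with a constant of order $L^{1/2}$. It follows that two switching processes of durations $T$ and $T^{3/2}$ which end in the same way produce the same local state, up to $O(T^{-\infty})$.
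2. By iteration, the process of duration $1/\epsilon$ can be replaced, near any given time, by a perturbation of the instantaneous vacuum which is so short that a first order expansion suffices. The mass gaps and PT symmetry then show that a single particle acquires only its dynamical phase.
3. Clustering extends this conclusion to any number of particles.

Two restrictions should be kept in mind. The switching functions have the product form specified in Section 3. The convergence in (1.1) is weak, and it is strong exactly on the vectors whose norm is preserved by $S_{\rm HR}$.

Section 2 collects the known results that we use, and Section 3 defines $S(g_\epsilon)$. The first step is carried out in Section 4. The other two are in Section 5, which ends with the main result, Theorem 5.7. Two technical proofs are given in the appendices.

## 2 Brief review of the P(φ)₂ models

### 2.1 Cutoff Hamiltonians

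Let $\mathcal F$ be the Fock space over $L^2(\mathbb R,dp)$ of the free scalar field of mass $m_0>0$ in two spacetime dimensions, with Hamiltonian $H_0$, momentum $P$ and number operator $N$. For a bounded open interval $O$, let $\mathcal A(O)$ be the von Neumann algebra of the time zero fields $\phi,\pi$ in $O$, and let $O_t=O+[-|t|,|t|]$. We put $\mathcal A_R=\mathcal A((-R,R))$ and denote by $\mathcal A$ the norm closure of $\bigcup_R\mathcal A_R$.

Space translations are $\sigma_x=\operatorname{Ad}e^{-ixP}$. The PT operator $\Theta$ is complex conjugation of momentum wave functions, so that $\Theta\phi(x)\Theta=\phi(-x)$.

Fix a real polynomial $\mathcal P$ which is bounded below, normalized by $\mathcal P(0)=0$. A *cutoff of size* $L\ge1$ is a measurable function $0\le h\le1$ vanishing outside $[-L,L]$. We set

$$V_h=\int h(x):\!\mathcal P(\phi(x))\!:dx,\qquad H_h(\lambda)=H_0+\lambda V_h .$$

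Unless otherwise stated, constants $C,c>0$ are independent of $h$, $\lambda$ and $\epsilon$. The symbol $O(T^{-\infty})$ means $O(T^{-n})$ for every $n$.

**(F1)** [GJ, Si]. For $\lambda\ge0$, $H_h(\lambda)$ is essentially self-adjoint on $D(H_0)\cap D(V_h)$. Its spectrum begins with a simple eigenvalue $E_h(\lambda)\ge-C_\lambda L$. The normalized eigenvector $\Omega_h(\lambda)$ belongs to $D(V_h)$ and is positive in the Schrödinger representation. Moreover $\|V_h(N+1)^{-\deg\mathcal P}\|\le CL$. For $X\in\mathcal A(O)$, the operator $e^{itH_h(\lambda)}Xe^{-itH_h(\lambda)}$ belongs to $\mathcal A(O_t)$ and depends only on the restriction of $h$ to $O_t$.

Taking $h=1$ on $O_t$ defines the dynamics $\alpha^\lambda_t$ on $\mathcal A$. We write $K_h(\lambda)=H_h(\lambda)-E_h(\lambda)$, and $\omega_{\lambda,h}$ for the state given by $\Omega_h(\lambda)$.

**(F2)** [GJS]. There are $\lambda_0,\gamma>0$ such that, for $0\le\lambda\le2\lambda_0$, truncated Euclidean correlations of two products of smeared Wick monomials decay like $e^{-\gamma d}$ in the distance $d$ of their supports. The bounds are uniform in $\lambda$, in spacetime cutoffs with values in $[0,1]$, under translations, and for uniformly bounded smearing functions supported in unit squares.

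Let $R_h(\lambda)$ be the inverse of $K_h(\lambda)$ on $\Omega_h(\lambda)^\perp$, extended by zero. By the Feynman–Kac–Nelson formula, (F2) gives

$$\operatorname{spec}K_h(\lambda)\subset\{0\}\cup[\gamma,\infty),\qquad \langle V_h\Omega_h(\lambda),R_h(\lambda)V_h\Omega_h(\lambda)\rangle\le CL. \tag{2.1}$$

Indeed, twice the last scalar product is the sum of the truncated correlations between the interactions in two unit squares, the first of which ranges over $O(L)$ squares in a time strip of width one.

### 2.2 The vacuum and its particles

**(F3)** [GJS, EEF]. If $\lambda_0$ is small enough, the following holds for $0\le\lambda\le\lambda_0$.

- As $h\to1$, the states $\omega_{\lambda,h}$ converge to the locally normal vacuum state $\omega_\lambda$ of a Wightman theory. In its GNS space $\mathcal H_\lambda$, the automorphism $\alpha^\lambda_t\sigma_x$ is implemented by $e^{itH_\lambda-ixP}$, and the vacuum vector $\Omega_\lambda$ is unique.
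- The mass spectrum lies in $\{0,m(\lambda)\}\cup[3m_0/2,\infty)$. The function $m$ is Lipschitz, $m(0)=m_0$, and $|m(\lambda)-m_0|\le m_0/4$.
- The subspace of mass $m(\lambda)$ is irreducible, and it has weight $Z(\lambda)\ge1/2$ in the two-point function of $\phi$.
- For each real $f\in C_c^\infty(\mathbb R)$, $\omega_\lambda(\phi(f)^4)$ is bounded uniformly in $\lambda$.

We omit the symbol of the GNS representation. Let $\Pi_1$ be the projection on the one-particle space, and let $e_\lambda(p)=(p^2+m(\lambda)^2)^{1/2}$. We identify $\Pi_1\mathcal H_\lambda$ with $L^2(\mathbb R,dp)$ by

$$\Pi_1\phi(f)\Omega_\lambda=Z(\lambda)^{1/2}(2e_\lambda)^{-1/2}\hat f .$$

Since $\omega_\lambda$ is a limit along even cutoffs, PT is implemented on $\mathcal H_\lambda$ by an antiunitary involution, again called $\Theta$. It acts on one-particle wave functions by complex conjugation.

For a state $\omega$, put $\omega(X;Y)=\omega(XY)-\omega(X)\omega(Y)$. If $X,Y$ are localized in intervals at distance $d$, the cluster theorem [Fr] gives

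$$|\omega_\lambda(X;Y)|\le e^{-m_0d/2}\big(\|X\Omega_\lambda\|\,\|X^*\Omega_\lambda\|\,\|Y\Omega_\lambda\|\,\|Y^*\Omega_\lambda\|\big)^{1/2}. \tag{2.2}$$

On $\Omega_\lambda^\perp$ the momentum is absolutely continuous. We write $\psi(p)$ for the components of the projection of $\psi$ on $\Omega_\lambda^\perp$ in the corresponding direct integral. Whenever the integrand is integrable,

$$\langle(X\Omega_\lambda)(p),(Y\Omega_\lambda)(p)\rangle=\frac1{2\pi}\int e^{ipx}\,\omega_\lambda(X^*;\sigma_xY)\,dx\quad\text{for a.e. }p. \tag{2.3}$$

Call a compact interval $I$ *small* if the set

$$\{(\sqrt{p^2+m^2},p):\ p\in I,\ |m-m_0|\le m_0/4\}$$

lies in an open rectangle $\Delta\times I'$ contained in $\{0<E<(p^2+9m_0^2/4)^{1/2}\}$. Every point is interior to a small interval. The rectangle meets the spectrum of $(H_\lambda,P)$ only in the mass shell.

For each small $I$ we fix a Schwartz function $F$ such that $\hat F(E,p)=\int F(u,x)e^{i(Eu-px)}du\,dx$ is real, has compact support in the rectangle, and equals one on the set above. For a local operator $A$ we put

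$$A_\lambda(F)=\int F(u,x)\,\alpha^\lambda_u\sigma_x(A)\,du\,dx,\qquad\text{so that}\qquad A_\lambda(F)\Omega_\lambda=\hat F(H_\lambda,P)A\Omega_\lambda .$$

The operator $A_\lambda(F)$ is *almost local*: its distance from $\mathcal A_R$ is $O(R^{-\infty})$.

**Proposition 2.1.** *For every small $I$ there is $A=\Theta A\Theta\in\mathcal A_1$, a linear combination of two Weyl operators, such that $w_\lambda=\Pi_1A\Omega_\lambda$ is smooth on $I$ and satisfies $w_\lambda\ge c>0$ there, for all $\lambda\in[0,\lambda_0]$.*

*Proof.* Take a real even $f_0\in C_c^\infty((-1,1))$ with $\hat f_0>0$ on $I$, and put $A=r^{-1}\sin(r\phi(f_0))$. Then $\Theta A\Theta=A$, so $w_\lambda$ is real.

The operator $D=A-\phi(f_0)$ satisfies $|D|\le r\phi(f_0)^2$, hence $\|D\Omega_\lambda\|\le Cr$. By spectral truncation, (2.2) applies to $D$ and its translates. Then (2.3) gives $\|(D\Omega_\lambda)(p)\|\le Cr$. Since $\Pi_1$ commutes with $P$,

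$$|w_\lambda-Z(\lambda)^{1/2}(2e_\lambda)^{-1/2}\hat f_0|\le Cr .$$

This proves the lower bound for a small fixed $r$. On $I$, the function $w_\lambda^2$ is given by (2.3) with $X=Y=A_\lambda(F)$. The integrand decreases rapidly by (2.2), so $w_\lambda$ is smooth. ∎

For $k\in C_c^\infty(\mathbb R)$ let $\check k(x)=(2\pi)^{-1}\int k(p)e^{ipx}dp$ and $\sigma_k=\int\check k(x)\sigma_x\,dx$. Then $\sigma_k(X)\Omega_\lambda=k(P)X\Omega_\lambda$. For smooth $f$ supported in $I$, the Haag–Ruelle creation operator

$$B^{\rm HR}_f(t)=\alpha^\lambda_t\sigma_k(A_\lambda(F)),\qquad k=fe^{-ite_\lambda}/w_\lambda,$$

satisfies $B_f^{\rm HR}(t)\Omega_\lambda=f$.

Let $\mathcal D$ be the set of vectors $\Phi=a^*(f_1)\cdots a^*(f_n)\Omega_0$, $n\ge0$, with smooth $f_j$ supported in pairwise disjoint small intervals $I_j$. It is total in $\mathcal F$.

**(F4)** [He, Ar]. There are isometries $\mathcal M_\pm:\mathcal F\to\mathcal H_\lambda$ such that, for $\Phi\in\mathcal D$,

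$$\mathcal M_\pm\Phi=\lim_{t\to\pm\infty}B^{\rm HR}_{f_1}(t)\cdots B^{\rm HR}_{f_n}(t)\Omega_\lambda .$$

They do not depend on the choices of $A$ and $F$, and $\Theta\mathcal M_-\Theta=\mathcal M_+$. By definition, $S_{\rm HR}=\mathcal M_+^*\mathcal M_-$.

## 3 The time dependent interaction and its S matrix

A *history* is a smooth function $t\mapsto\lambda(t)\in[0,\lambda_0]$ whose domain is a finite union of closed intervals, on each of which it is monotone or strictly positive. The following is proved in Appendix A.

**Proposition 3.1.** *For every history and every cutoff $h$, the Hamiltonians $H(t)=H_h(\lambda(t))$ generate a strongly continuous unitary propagator $U(t,s)$ with the following properties.*

*(a) If $y$ is a $C^1$ function with values in $\mathcal F$, $y(t)\in D(H(t))$, and $g=(i\partial_t-H(t))y$ is continuous, then*

$$y(t)=U(t,s)y(s)-i\int_s^tU(t,u)g(u)\,du. \tag{3.1}$$

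*(b) For $X\in\mathcal A(O)$, the operator $U(t,s)^*XU(t,s)$ belongs to $\mathcal A(O_{t-s})$ and depends only on the restriction of $h$ to $O_{t-s}$.*

Suppose that $\lambda\le\ell$ between $s$ and $t$. Applying (3.1) to the free evolution of a vector $\Phi\in D(H_0)\cap D(N^{\deg\mathcal P})$ gives

$$\|(U(t,s)-e^{-i(t-s)H_0})\Phi\|\le C\ell L\,|t-s|\,\|(N+1)^{\deg\mathcal P}\Phi\|. \tag{3.2}$$

Taking $h=1$ on $O_{t-s}$ in (b), we obtain locally normal automorphisms $\tau_{s,t}(X)=U(t,s)^*XU(t,s)$ of $\mathcal A$. They commute with $\sigma_x$, reduce to $\alpha^\lambda_{t-s}$ where the history is constant, and obey the *temporal factorization*

$$\tau_{r,t}=\tau_{r,s}\,\tau_{s,t}. \tag{3.3}$$

We now specify the switching. Fix $0<\lambda_*\le\lambda_0$ and $s_0>0$, together with the following functions.

- The time cutoff $\chi\in C_c^\infty((-s_0,s_0))$ equals one near $0$. It is nondecreasing on $(-\infty,0]$ and nonincreasing on $[0,\infty)$.
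- The space cutoff $h$ has compact support and values in $[0,1]$. It equals one near $[-s_0,s_0]$.

The second condition says that particles colliding near the origin never meet the spatial edge of the interaction region. Choose $s_1>0$ such that $\chi=1$ on $[-2s_1,2s_1]$ and $h=1$ on $[-s_0-6s_1,s_0+6s_1]$.

Let $U_\epsilon$ be the propagator for the history $\lambda_*\chi(\epsilon t)$ and the cutoff $h_\epsilon(x)=h(\epsilon x)$. The operators $U^\pm_\epsilon=U_\epsilon(0,t)e^{-itH_0}$ are independent of $t$ for $\pm t\ge s_0/\epsilon$. Bogoliubov's S matrix and the retarded interacting observables are

$$S(g_\epsilon)=(U_\epsilon^+)^*U_\epsilon^-,\qquad X^{\rm ret}_\epsilon(t)=(U_\epsilon^-)^*\,U_\epsilon(t,0)^*XU_\epsilon(t,0)\,U_\epsilon^- .$$

Conjugation with $\Theta$ exchanges $U_\epsilon^+$ and $U^-_\epsilon$ and reflects $\chi$ and $h$. It will therefore be enough to study negative times.

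The mass changes during the switching. This is accounted for by

$$\varphi_\pm(p)=\int_{\pm s>0}\big(e_{\lambda_*\chi(s)}(p)-e_0(p)\big)\,ds,\qquad\Gamma^\pm_\epsilon=\Gamma(e^{i\varphi_\pm/\epsilon}). \tag{3.4}$$

## 4 Adiabatic analysis of the theory with a spatial cutoff

In this section $h$ is an arbitrary cutoff of size $L$, and we often drop it from the notation.

For $\lambda>0$ the operators $H(\lambda)$ have a common form domain, on which $V$ is a bounded form (see Appendix A). They are thus an analytic family of type (B) [Ka]. In particular, $E'=\langle\Omega,V\Omega\rangle$ and $E''=-2\langle V\Omega,RV\Omega\rangle$.

**Proposition 4.1.** *For $0<\lambda\le\lambda_0$, the form $W=\lambda(V-E'(\lambda))$ satisfies*

$$\pm W\le CL^{1/2}(K(\lambda)+1).$$

*Proof.* For real $|z|\le1/2$, Taylor's formula and (2.1) give

$$K(\lambda)+zW=H(\lambda+z\lambda)-E(\lambda)-z\lambda E'(\lambda)\ge E(\lambda+z\lambda)-E(\lambda)-z\lambda E'(\lambda)\ge-CLz^2 .$$

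Take $z=\mp L^{-1/2}/2$. ∎

With this bound, the usual superadiabatic iteration (compare [Ne]) can be controlled in a growing volume.

**Proposition 4.2.** *Let $\lambda(t)>0$ be a history with $|\lambda^{(k)}|\le C_k\eta^k\lambda$ for all $k\ge1$, and suppose that $\mu:=\eta L^{1/2}\le1$. For each $n$ there are unit vectors $\hat\Psi_n(t)$ such that*

$$\inf_{|z|=1}\|U(t,s)\hat\Psi_n(s)-z\hat\Psi_n(t)\|\le C_n'\,\mu^{n}|t-s| .$$

*The vector $\hat\Psi_n(t)$ depends only on $h$ and on the Taylor series of $\lambda$ at $t$. It equals $\Omega(\lambda(t))$ if all derivatives of $\lambda$ vanish at $t$.*

*Proof.* Fix $t$ and consider $K+zW$ at the coupling $\lambda(t)$. By Proposition 4.1 and a Neumann series, $(K+zW-\zeta)^{-1}$ is uniformly bounded and analytic in $z$ for complex $|z|\le cL^{-1/2}$ and $\gamma/4\le|\zeta|\le\gamma/2$. Hence there is a simple eigenvalue $\nu(z)$ with $|\nu(z)|\le\gamma/4$. Its projection and its reduced resolvent are

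$$-\frac1{2\pi i}\oint(K+zW-\zeta)^{-1}d\zeta,\qquad\frac1{2\pi i}\oint\frac{(K+zW-\zeta)^{-1}}{\zeta-\nu(z)}\,d\zeta,$$

with integrals over $|\zeta|=\gamma/2$. By Cauchy's estimates, their $k$-th derivatives at $z=0$ are $O(L^{k/2})$.

Write $y=O_*(\mu^j)$ if $\|\partial_t^ky\|=O(\mu^{j+k})$ for every $k\ge0$. Substituting $z=\lambda(t')/\lambda(t)-1$ and differentiating at $t'=t$, we find that $R$ and the ground state projection $\Pi$ are $O_*(1)$. Since $\Omega$ is real and normalized, $\dot\Omega=\dot\Pi\Omega$, and so $\Omega=O_*(1)$ as well.

Put $\mathcal G(y)=i\dot y-i\langle\Omega,\dot y\rangle y$, and define

$$\Psi_{-1}=0,\qquad\Psi_{n+1}=\Omega+R\,\mathcal G(\Psi_n).$$

For $n\ge0$ we have $\langle\Omega,\Psi_n\rangle=1$. Thus $\mathcal G(\Psi_n)\perp\Omega$ and $K\Psi_{n+1}=\mathcal G(\Psi_n)$.

If $y,y'=O_*(1)$ and $y-y'=O_*(\mu^j)$, then $\mathcal G(y)-\mathcal G(y')=O_*(\mu^{j+1})$. By induction $\Psi_n-\Psi_{n-1}=O_*(\mu^n)$, and therefore

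$$\mathcal G(\Psi_n)-K\Psi_n=\mathcal G(\Psi_n)-\mathcal G(\Psi_{n-1})=O(\mu^{n+1}).$$

Since $\|\Psi_n\|\ge1$, the vector $\hat\Psi_n=\Psi_n/\|\Psi_n\|$ satisfies $(i\partial_t-H(t)-\kappa(t))\hat\Psi_n=O(\mu^{n+1})$ for a continuous scalar function $\kappa$. The scalar product with $\hat\Psi_n$ shows that $\operatorname{Im}\kappa=O(\mu^{n+1})$. Remove $\operatorname{Re}\kappa$ by a phase factor and apply (3.1). ∎

We say that a family of histories on $(-\infty,0]$ has *scale* $T$ if, with constants uniform in the family,

$$\lambda(t)=0\ \text{ for }t\le-CT,\qquad|\lambda^{(k)}|\le C_kT^{-k},\qquad\lambda(s)\le C\lambda(t)\ \text{ for }s\le t .$$

The Landau–Kolmogorov inequality $\|f^{(k)}\|_\infty\le C_{k,n}\|f\|_\infty^{1-k/n}\|f^{(n)}\|_\infty^{k/n}$ on the half line $(-\infty,t]$ then gives

$$|\lambda^{(k)}(t)|\le C_{k,n}T^{-k}\lambda(t)^{1-k/n},\qquad n>k. \tag{4.1}$$

Such a history produces the vector $\psi_\lambda=U(0,s)\Omega_0$, where $s\le-CT$. We write $\psi\simeq\psi'$ if $\inf_{|z|=1}\|\psi-z\psi'\|=O(T^{-\infty})$. The next result says that $\psi_\lambda$ forgets the time cutoff.

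**Proposition 4.3.** *Let $T\le T'\le T^{3/2}$ and $L\le CT^{3/2}$. If histories $\lambda,\lambda'$ of scales $T,T'$ have the same Taylor series at $0$, then $\psi_\lambda\simeq\psi_{\lambda'}$. If all derivatives of $\lambda$ vanish at $0$, then $\psi_\lambda\simeq\Omega_h(\lambda(0))$.*

*Proof.* Fix a large $M$ and put $\ell=T^{-M}$. Let $\zeta$ be smooth and nondecreasing, with $\zeta(y)=1$ for $y\le1/2$ and $\zeta(y)=y$ for $y\ge2$. Replace $\lambda$ by the positive history $\lambda^\sharp=\ell\zeta(\lambda/\ell)$, started at a time $s=-CT'$ up to which $\lambda$ vanishes.

Up to the last time at which $\lambda\le2\ell$, both $\lambda$ and $\lambda^\sharp$ are $O(\ell)$. Afterwards they coincide. By (3.2), the replacement changes $U(0,s)\Omega_0$ by $O(\ell T^3)$.

The initial vector can be changed too. Since $E$ is concave and $E(0)=0$,

$$\gamma\,\|(1-\Pi(\ell))\Omega_0\|^2\le\langle\Omega_0,K(\ell)\Omega_0\rangle=-E(\ell)\le C\ell L. \tag{4.2}$$

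So we may start from $\Omega(\ell)$, at a cost $O((\ell L)^{1/2})$.

The history $\lambda^\sharp$ is constant where $\lambda\le\ell/2$. Elsewhere, (4.1) with $n\ge8M$ and the chain rule give $|\partial_t^k\lambda^\sharp|\le C_kT^{-7k/8}\lambda^\sharp$. Proposition 4.2 therefore applies with $\mu\le CT^{-1/8}$. Up to a phase, $\psi_\lambda$ differs from the vector $\hat\Psi_n(0)$ of $\lambda^\sharp$ by

$$O\big(T^{3-M}+T^{3/4-M/2}+T^{3/2-n/8}\big).$$

The same holds for $\lambda'$, with the same $\hat\Psi_n(0)$. As $M$ and $n$ are arbitrary, the first claim follows.

For the second claim, note that $\hat\Psi_n(0)=\Omega(\lambda^\sharp(0))$. Either $\lambda^\sharp(0)=\lambda(0)$, or both numbers are at most $2\ell$. In the latter case, the estimate (4.2) applies to both ground states. ∎

From now on, $\chi_0$ is a smooth nondecreasing function which vanishes on $(-\infty,-1]$ and equals one on $[-1/2,\infty)$.

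**Corollary 4.4.** *If $h$ has size at most $CR$ and equals one on $(-2R,2R)$, then $\|(\omega_{\lambda,h}-\omega_\lambda)|_{\mathcal A_R}\|=O(R^{-\infty})$, uniformly in $\lambda\in[0,\lambda_0]$.*

*Proof.* By Proposition 3.1(b), the history $\lambda\chi_0(t/R)$ produces the same state on $\mathcal A_R$ for all such $h$. By Proposition 4.3, any two of the states $\omega_{\lambda,h}$ thus differ by $O(R^{-\infty})$ on $\mathcal A_R$. Let $h_j$ be the characteristic function of $[-2^{j+1}R,2^{j+1}R]$. Compare $h$ with $h_0$, and $h_j$ with $h_{j+1}$ at scale $2^jR$. The errors are summable, and $\omega_{\lambda,h_j}\to\omega_\lambda$. ∎

## 5 Adiabatic limits

We return to the functions $\chi,h$ of Section 3 and write $\lambda(t)=\lambda_*\chi(\epsilon t)$. The weak adiabatic limit follows at once.

**Theorem 5.1.** *We have $|\langle\Omega_0,S(g_\epsilon)\Omega_0\rangle|=1-O(\epsilon^\infty)$. Uniformly for $X$ in the unit ball of $\mathcal A_{3s_1/\epsilon}$,*

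$$\begin{aligned}\langle U^-_\epsilon\Omega_0,XU^-_\epsilon\Omega_0\rangle&=\omega_{\lambda_*}(X)+O(\epsilon^\infty),\\ \frac{\langle U^+_\epsilon\Omega_0,XU^-_\epsilon\Omega_0\rangle}{\langle\Omega_0,S(g_\epsilon)\Omega_0\rangle}&=\omega_{\lambda_*}(X)+O(\epsilon^\infty).\end{aligned} \tag{5.1}$$

*Proof.* Proposition 4.3 with $T=1/\epsilon$ and its PT reflection give $U_\epsilon^\pm\Omega_0\simeq\Omega_{h_\epsilon}(\lambda_*)$. Now use Corollary 4.4. ∎

Take $X=\alpha^{\lambda_*}_{t_1}(X_1)\cdots\alpha^{\lambda_*}_{t_n}(X_n)$ with local $X_j$. The first formula in (5.1) is then the convergence of the Wightman functions of the retarded observables. For $t_1\ge\dots\ge t_n$, the second is the Gell-Mann–Low formula.

To follow particles, we need the state during the switching. Using the automorphisms of the history $\lambda(t)$, put

$$\tau_t=\alpha^0_s\,\tau_{s,t}\quad(s\le-s_0/\epsilon),\qquad\omega^t=\omega_0\circ\tau_t .$$

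The state $\omega^t$ is translation invariant.

Let $t_\epsilon$ be the first time at which $\lambda(t)=\epsilon^3$. For $t\in[t_\epsilon,0]$ we write $\bar\lambda=\lambda(t)$. The estimates up to Proposition 5.5 are uniform in such $t$. Put $\eta=\epsilon^{9/10}$. By (4.1), $|\lambda^{(k)}|\le C_k\eta^k\lambda$ at all times before $2s_1/\epsilon$ at which $\lambda\ge\epsilon^3/2$. Integrating the case $k=1$, we obtain for small $\epsilon$

$$\bar\lambda/2\le\lambda(t+u)\le2\bar\lambda,\qquad|\lambda^{(k)}(t+u)|\le C_k\eta^k\bar\lambda\qquad\text{for }|u|\le2\epsilon^{-2/3}. \tag{5.2}$$

Fix an odd function $\vartheta\in C_c^\infty((-2,2))$ with $|\vartheta|\le2$ and $\vartheta(y)=y$ on $[-1,1]$. For $T\le\epsilon^{-2/3}$, define the *short history*

$$\tilde\lambda(u)=\lambda\big(t+T\vartheta(u/T)\big).$$

It equals $\lambda(t+u)$ for $|u|\le T$ and $\bar\lambda$ for $|u|\ge2T$. Let $\tilde\tau_{u',u}$ be its automorphisms, and set

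$$\tilde\tau_u=\alpha^{\bar\lambda}_{-2T}\,\tilde\tau_{-2T,u},\qquad\tilde\omega^{t,T}=\omega_{\bar\lambda}\circ\tilde\tau_0=\omega_{\bar\lambda}\circ\tilde\tau_{-2T,0}.$$

We use the scales $T_j=\epsilon^{-(2/3)^j}$, for which $T_{j-1}=T_j^{3/2}$.

**Proposition 5.2.** *For each fixed $j\ge1$ and $C>0$, the states $\omega^t$ and $\tilde\omega^{t,T_j}$ differ by $O(\epsilon^\infty)$ in norm on $\mathcal A_{CT_{j-1}}$.*

*Proof.* On $u\le0$ consider the histories

$$\lambda_{[0]}(u)=\lambda(t+u),\qquad\lambda_{[i]}(u)=\chi_0(u/T_i+2)\,\lambda\big(t+T_i\vartheta(u/T_i)\big),\quad1\le i\le j .$$

By (5.2), $\lambda_{[i]}$ has scale $T_i$. All these histories agree near $0$.

By Proposition 3.1(b), the states produced by $\lambda_{[i-1]}$ and $\lambda_{[i]}$ on $\mathcal A_{CT_{i-1}}$ can be computed with the characteristic function of $[-C'T_{i-1},C'T_{i-1}]$ as cutoff, for $C'$ large. By Proposition 4.3 they differ by $O(\epsilon^\infty)$. Thus, on $\mathcal A_{CT_{j-1}}$, we can compute $\omega^t$ with $\lambda_{[j]}$.

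At time $-2T_j$ this history has the value $\bar\lambda$ and vanishing derivatives. By Proposition 4.3 and Corollary 4.4, its state at that time equals $\omega_{\bar\lambda}$ on $\mathcal A_{(C+2)T_{j-1}}$, up to $O(\epsilon^\infty)$. From then on $\lambda_{[j]}$ is the short history, and (3.3) concludes the proof. ∎

We now fix

$$T=T_5=\epsilon^{-32/243},\qquad\beta=\eta T^{5/2},\qquad\text{so that}\qquad T\beta\to0,\quad\beta^2/\epsilon\to0. \tag{5.3}$$

**Corollary 5.3.** *Let $X,Y$ be localized in intervals at distance $d\ge10T$, whose union has diameter at most $Cd$. Then $\omega^t(X;Y)$ and $\tilde\omega^{t,T}(X;Y)$ are $O(d^{-\infty})\|X\|\|Y\|$, uniformly in $\epsilon$.*

*Proof.* The automorphism $\tilde\tau_{-2T_j,0}$ enlarges localization intervals by $2T_j$ on each side. So for $d\ge10T_j$ the bound for $\tilde\omega^{t,T_j}$ follows from (2.2). In the same way, the bound for $\omega^t=\omega_0\circ\tau_{-s_0/\epsilon,t}$ follows when $d\ge4s_0T_0$.

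Any remaining $d$ satisfies $10T_j\le d\le(10+4s_0)T_{j-1}$ for some $1\le j\le5$. After a translation, Proposition 5.2 replaces $\omega^t$ by $\tilde\omega^{t,T_j}$, with an error $O(\epsilon^\infty)=O(d^{-\infty})$. ∎

We turn to a single particle. Fix a small interval $I$, with $F$ and $A$ as in Section 2.2. Define a second test function $F^\flat$ by

$$\hat F^\flat(E,p)=i\big(E-e_{\bar\lambda}(p)\big)\hat F(E,p).$$

It stays in a bounded set of Schwartz functions, and $A_{\bar\lambda}(F^\flat)\Omega_{\bar\lambda}=0$. For $F'\in\{F,F^\flat\}$ put

$$X_t(F')=\int F'(u,x)\,\tau_{t,t+u}\sigma_x(A)\,du\,dx,\qquad Y(F')=\int F'(u,x)\,\tilde\tau_u\sigma_x(A)\,du\,dx .$$

The short history is a small perturbation of the constant coupling $\bar\lambda$. Its first order expansion, carried out in Appendix B, gives the following estimates.

**Proposition 5.4.** *The vectors $\tilde\xi=Y(F)\Omega_{\bar\lambda}$ and $\tilde r=Y(F^\flat)\Omega_{\bar\lambda}$ satisfy*

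$$\|\tilde\xi-A_{\bar\lambda}(F)\Omega_{\bar\lambda}\|+\|\tilde r\|\le C\beta,\qquad\|(1-\Pi_1)\tilde r\|+\|\Theta\tilde r-\tilde r\|\le C\beta^2 .$$

The two terms in the second estimate control, respectively, transitions to the continuum and a possible geometric phase.

For smooth $f$ supported in $I$ and any $t\le0$, define

$$\theta_t(p)=\int_0^te_{\lambda(u)}(p)\,du,\qquad k_t=fe^{-i\theta_t}/w_{\lambda(t)},$$

$$C_f(t)=\sigma_{k_t}\big(X_t(F)-\omega^t(X_t(F))\big),\qquad B_f(t)=\tau_t(C_f(t)).$$

**Proposition 5.5.** *As $\epsilon\to0$, $\ \sup_{t_\epsilon\le t\le0}\|B_f(t)\Omega_0-e^{i\varphi_-/\epsilon}f\|\to0$.*

*Proof.* Let $\xi(t)$ and $r(t)$ be the projections on $\Omega_0^\perp$ of $\tau_t(X_t(F))\Omega_0$ and $\tau_t(X_t(F^\flat))\Omega_0$. By (3.3),

$$\tau_t(X_t(F))=\int F(u-t,x)\,\tau_u\sigma_x(A)\,du\,dx .$$

Hence $\xi$ is smooth in $t$, and

$$\dot\xi(t)-ie_{\lambda(t)}(P)\xi(t)=r(t),\qquad B_f(t)\Omega_0=k_t(P)\xi(t). \tag{5.4}$$

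*Comparison with the short history.* By (2.3), the Gram matrix of $\xi(t,p),r(t,p)$ is the Fourier transform of

$$\omega^t\big(X_t(F')^*;\sigma_xX_t(F'')\big),\qquad F',F''\in\{F,F^\flat\}.$$

The Gram matrix of $\tilde\xi(p),\tilde r(p)$ is given by the same expression, with $\tilde\omega^{t,T}$ and $\tilde\tau_{0,u}$ in place of $\omega^t$ and $\tau_{t,t+u}$.

All the operators involved are uniformly almost local, and the two evolutions agree for $|u|\le T$. For $|x|\le20T$, the two expressions therefore differ by $O(\epsilon^\infty)$, by Proposition 5.2. For $|x|\ge20T$, approximate the operators in $\mathcal A_{|x|/4}$. Corollary 5.3 shows that both expressions are $O(|x|^{-\infty})$. So the two Gram matrices differ by $O(\epsilon^\infty)$, uniformly in $p$.

The same splitting of the $x$ integral, with (2.2) and the first estimate of Proposition 5.4, gives $\|\tilde\xi(p)\|^2=w_{\bar\lambda}(p)^2+O(T\beta)$ on $I$. Thus

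$$\|\xi(t,p)\|=w_{\lambda(t)}(p)+O(T\beta)\ge c/2\qquad\text{for a.e. }p\in I. \tag{5.5}$$

*The vector $r$ is nearly a real multiple of $\xi$.* The wave function $r_1=\frac12(1+\Theta)\Pi_1\tilde r$ is real. By Proposition 5.4, $\|r_1\|\le C\beta$ and $\|\tilde r-r_1\|\le C\beta^2$. Put $\rho=r_1/w_{\bar\lambda}$ on $I$. Then

$$\tilde r-\rho\tilde\xi=(\tilde r-r_1)-\rho(\tilde\xi-w_{\bar\lambda})\quad\text{on }I,$$

and the Schwarz inequality gives $\int_I\|\tilde r(p)-\rho(p)\tilde\xi(p)\|\,dp\le C\beta^2$. Passing to the other Gram matrix changes the integrand by at most $(1+|\rho(p)|)\,O(\epsilon^\infty)$. Since $\rho$ is real,

$$\int_I\operatorname{dist}\big(r(t,p),\mathbb R\,\xi(t,p)\big)\,dp\le C\beta^2. \tag{5.6}$$

*Integration in time.* By Fubini's theorem we can choose $\xi(t,p)$ absolutely continuous in $t$ for a.e. $p$, with the lower bound in (5.5) valid for all $t\in[t_\epsilon,0]$. Consider the unit vectors $v(t,p)=e^{-i\theta_t(p)}\xi(t,p)/\|\xi(t,p)\|$. By (5.4),

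$$\|\partial_tv\|=\operatorname{dist}(r,\mathbb R\xi)/\|\xi\| .$$

From (5.5), (5.6) and (5.3) we get

$$\int_I\|v(t,p)-v(t_\epsilon,p)\|^2dp\le2\int_I\|v(t,p)-v(t_\epsilon,p)\|\,dp\le C\beta^2/\epsilon\to0. \tag{5.7}$$

*The initial value.* Up to time $t_\epsilon+T$ the coupling is at most $2\epsilon^3$. Apply (3.2), with $L$ and $|t-s|$ of order $1/\epsilon$, to $\Omega_0$ and to $\sigma_x(A)\Omega_0$, which is a combination of coherent vectors. We find

$$\xi(t_\epsilon)=e^{it_\epsilon H_0}A_0(F)\Omega_0+O(\epsilon).$$

Since $m$ is Lipschitz, $t_\epsilon e_0-\theta_{t_\epsilon}=\varphi_-/\epsilon+O(\epsilon^2)$. Hence, in $L^2$ over $I$, $v(t_\epsilon,\cdot)$ differs by $o(1)$ from the one-particle wave function $e^{i\varphi_-/\epsilon}$.

Finally, (5.4) and (5.5) give $(B_f(t)\Omega_0)(p)=f(p)v(t,p)(1+O(T\beta))$. The claim follows from (5.7). ∎

To treat several particles we advance their creation operators in discrete time steps, a device familiar from Haag–Ruelle theory (see e.g. [Dy]).

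**Proposition 5.6.** *For every $\Phi\in\mathcal D$ there are operators $X_\epsilon^\pm\in\mathcal A_{3s_1/\epsilon}$, with norms polynomially bounded in $1/\epsilon$, such that $X^\pm_\epsilon\Omega_{\lambda_*}\to\mathcal M_\pm\Phi$ and, in norm,*

$$U^-_\epsilon\Gamma^-_\epsilon\Phi=X^-_\epsilon U^-_\epsilon\Omega_0+o(1),\qquad U^+_\epsilon(\Gamma^+_\epsilon)^*\Phi=X^+_\epsilon U^+_\epsilon\Omega_0+o(1).$$

*Proof.* By PT reflection it suffices to treat the sign $-$. Let $\Phi=a^*(f_1)\cdots a^*(f_n)\Omega_0$. Write $B_j,C_j$ for $B_{f_j},C_{f_j}$, and put $f_j^\epsilon=e^{i\varphi_-/\epsilon}f_j$.

*Localization.* Let $t=s/\epsilon$ with $s<0$ fixed. Then $\epsilon\,\partial_p\theta_t(p)$ equals

$$x(s,p)=\int_0^s\frac{p}{e_{\lambda_*\chi(s')}(p)}\,ds' .$$

Outside any fixed neighbourhood of the interval $x(s,I_j)$, in the variable $\epsilon x$, integration by parts gives $|\check k_t(x)|\le C_N(\epsilon^{-1}+|x|)^{-N}$. Thus $\|C_j(t)\|\le C/\epsilon$, and up to $O(\epsilon^\infty)$ the operator $C_j(t)$ is localized where $\epsilon x$ lies in that neighbourhood.

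The function $x(s,p)$ is continuous, strictly monotone in $p$, and satisfies $|\partial_sx|\le1$. So there is $\delta>0$ such that the intervals $x(s,I_j)$ have mutual distances at least $6\delta$ for all $s\in[-s_0,-s_1]$. Take a finite partition of $[-s_0,-s_1]$ of mesh at most $\delta$ which avoids the point $\inf\operatorname{supp}\chi$.

At a partition point with $\chi(s)>0$, Proposition 5.5 and Corollary 5.3 apply for small $\epsilon$. At any other partition point, $\omega^t=\omega_0$ and $B_j(t)=B^0_j(t)+O(\epsilon^\infty)$. Here

$$B_j^0(t)=\alpha^0_t\sigma_{k_t}(A_0(F)),\qquad B_j^0(t)\Omega_0=f_j^\epsilon,$$

with $A,F,k_t$ those belonging to $f_j$. In both cases, $B_j(t)\Omega_0=f_j^\epsilon+o(1)$, and $\omega^t$ clusters up to $O(\epsilon^\infty)$ at distances of order $1/\epsilon$.

*One step.* Let $t,t'$ correspond to consecutive partition points. The difference $\prod_jB_j(t')-\prod_jB_j(t)$ is a sum of $n$ terms $\tau_t(D_1\cdots D_n)$. In each term, one factor is $D_j=\tau_{t,t'}(C_j(t'))-C_j(t)$, and each of the others is $C_l(t)$ or $\tau_{t,t'}(C_l(t'))$.

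Up to $O(\epsilon^\infty)$, the $D_l$ are localized in intervals at mutual distances at least $\delta/\epsilon$, within a region of size $O(1/\epsilon)$. Their norms are $O(1/\epsilon)$. Locality and clustering give

$$\|\tau_t(D_1\cdots D_n)\Omega_0\|^2=\prod_l\omega^t(D_l^*D_l)+O(\epsilon^\infty).$$

The $j$-th factor is $\|(B_j(t')-B_j(t))\Omega_0\|^2=o(1)$, and the others are bounded. The number of steps does not depend on $\epsilon$, so

$$\prod_jB_j(-s_0/\epsilon)\,\Omega_0=\prod_jB_j(-s_1/\epsilon)\,\Omega_0+o(1). \tag{5.8}$$

*The left hand side.* Let $t=-s_0/\epsilon$. The operator $B^0_j(t)$ is an integral of Weyl operators $\alpha^0_{t+u}\sigma_x(e^{\pm ir\phi(f_0)})$. Taking the commutator with $a^*(f_l^\epsilon)$ multiplies such an operator by a constant times

$$\int\hat f_0\,e_0^{-1/2}f_l\,e^{i(px-\theta_t-ue_0)}\,dp .$$

This function is bounded. For $l\ne j$ it is $O(\epsilon^\infty)$ when $|u|\le\epsilon^{-1/2}$ and $\epsilon x$ is within $\delta$ of $x(-s_0,I_j)$, again by integration by parts. The remaining $(u,x)$ contribute $O(\epsilon^\infty)$ to the integral defining $B_j^0(t)$.

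Hence all iterated commutators of $B_j^0(t)$ with the $a^*(f^\epsilon_l)$, $l\neq j$, have norm $O(\epsilon^\infty)$. It follows that

$$B^0_j(t)\prod_{l>j}a^*(f^\epsilon_l)\,\Omega_0=\prod_{l>j}a^*(f^\epsilon_l)\,B^0_j(t)\Omega_0+O(\epsilon^\infty)=\prod_{l\ge j}a^*(f^\epsilon_l)\,\Omega_0+O(\epsilon^\infty).$$

By induction, the left hand side of (5.8) is $\Gamma^-_\epsilon\Phi+O(\epsilon^\infty)$.

*The right hand side.* Let $t=-s_1/\epsilon$. The coupling equals $\lambda_*$ on $[2t,-2t]$. Therefore $\theta_t=te_{\lambda_*}$, $\tau_t=\tau_0\alpha_t^{\lambda_*}$, and $X_t(F)=A_{\lambda_*}(F)+O(\epsilon^\infty)$. The short history is constant, so Proposition 5.2 and $\hat F(0,0)=0$ give $\omega^t(X_t(F))=O(\epsilon^\infty)$. Thus

$$B_j(t)=\tau_0\big(B^{\rm HR}_{f_j}(t)\big)+O(\epsilon^\infty).$$

Since $|x(-s_1,p)|\le s_1$, the product $\prod_jB_{f_j}^{\rm HR}(t)$ is within $O(\epsilon^\infty)$ of some $X^-_\epsilon\in\mathcal A_{3s_1/\epsilon}$, of norm $O(\epsilon^{-n})$. By (F4), $X^-_\epsilon\Omega_{\lambda_*}\to\mathcal M_-\Phi$. By Proposition 3.1(b) and the choice of $s_1$, we have $\tau_0(X_\epsilon^-)=(U_\epsilon^-)^*X^-_\epsilon U_\epsilon^-$. Applying $U_\epsilon^-$ to (5.8) concludes the proof. ∎

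We can now take the strong adiabatic limit.

**Theorem 5.7.** *Let $\mathcal P$ be bounded below, let $0<\lambda_*\le\lambda_0$, and let $\chi,h$ be as in Section 3. Then, in the weak operator topology of $\mathcal F$,*

$$S^{\rm ren}_\epsilon:=\frac{\Gamma^+_\epsilon\,S(g_\epsilon)\,\Gamma^-_\epsilon}{\langle\Omega_0,S(g_\epsilon)\Omega_0\rangle}\ \longrightarrow\ S_{\rm HR}\qquad(\epsilon\to0),$$

*where $S_{\rm HR}$ is the Haag–Ruelle S matrix at coupling $\lambda_*$. In particular, the limit is independent of $\chi$ and $h$. The vectors $S_\epsilon^{\rm ren}\Phi$ converge in norm if and only if $\|S_{\rm HR}\Phi\|=\|\Phi\|$.*

*Moreover, for every local $X$ and every $t$,*

$$(\Gamma_\epsilon^-)^*X_\epsilon^{\rm ret}(t)\,\Gamma_\epsilon^-\ \longrightarrow\ \mathcal M_-^*\,\alpha^{\lambda_*}_t(X)\,\mathcal M_-\quad\text{weakly}.$$

*Proof.* By Theorem 5.1, $S^{\rm ren}_\epsilon$ is a unitary operator times a number whose modulus tends to one. It is therefore enough to consider matrix elements between vectors $\Psi,\Phi\in\mathcal D$.

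Take $X^+_\epsilon$ for $\Psi$ and $X^-_\epsilon$ for $\Phi$ from Proposition 5.6. Their norms grow at most polynomially, so (5.1) gives

$$\langle\Psi,S^{\rm ren}_\epsilon\Phi\rangle=\frac{\langle X^+_\epsilon U^+_\epsilon\Omega_0,X^-_\epsilon U^-_\epsilon\Omega_0\rangle}{\langle\Omega_0,S(g_\epsilon)\Omega_0\rangle}+o(1)=\omega_{\lambda_*}\big((X^+_\epsilon)^*X^-_\epsilon\big)+o(1).$$

The right hand side tends to $\langle\mathcal M_+\Psi,\mathcal M_-\Phi\rangle$. The criterion for norm convergence follows because $\|S^{\rm ren}_\epsilon\Phi\|\to\|\Phi\|$.

For small $\epsilon$ we have $X^{\rm ret}_\epsilon(t)=(U_\epsilon^-)^*\alpha_t^{\lambda_*}(X)U_\epsilon^-$. The last claim follows in the same way, using the incoming operators for both vectors and the first formula in (5.1). ∎

For even $\mathcal P$ and small coupling, $S_{\rm HR}$ is unitary on even states of energy below $4m(\lambda_*)-\delta$, where $\delta\to0$ with the coupling [SZ]. The convergence is therefore strong on two-particle states in that range. On one-particle states $S_{\rm HR}=1$, so the phases (3.4) are those actually acquired by a single particle.

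## 6 Outlook

The smallness of the coupling entered only through (F2) and (F3). It is natural to expect the same results along any path of couplings on which the vacuum and the one-particle shell remain isolated. Our method says nothing about paths which cross a phase transition.

We have not treated switching functions which are not products. Particles then cross regions where the coupling varies in space, and a mass counterterm as in [EG2] should be needed to prevent their deflection.

The dimension entered through the condition $L^{1/2}\ll T$, where causality requires $L\gtrsim T$. In two space dimensions this condition just fails. The $\phi^4_3$ model would thus require, besides its ultraviolet renormalization, a local form of Proposition 4.2.

## Appendix A. Basic properties of the propagators

*Proof of Proposition 3.1.* Here $h$ is fixed and constants may depend on it. Choose $c>0$ such that $q_\lambda:=H_h(\lambda)+c\ge1$ for $0\le\lambda\le4\lambda_0$. On $D(H_0)\cap D(V)$ we have

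$$\lambda V=H_h(\lambda)-H_0=H_h(2\lambda)-H_h(\lambda).$$

For $\lambda\le2\lambda_0$ this gives

$$\pm\lambda V\le q_\lambda,\qquad H_0\le2q_\lambda. \tag{A.1}$$

Hence the forms $q_\lambda$, $0<\lambda\le2\lambda_0$, have a common domain $Q$, on which $V$ extends to a bounded form. For $\lambda\le\lambda_0$, the identity $(2\lambda_0-\lambda)V=q_{2\lambda_0}-q_\lambda$ gives $V\ge-q_\lambda/\lambda_0$. Thus

$$q_{\lambda'}\le\big(1+(\lambda-\lambda')/\lambda_0\big)q_\lambda\qquad\text{for }\lambda'\le\lambda\le\lambda_0. \tag{A.2}$$

*Positive coupling.* On a compact interval where $\lambda>0$ the construction is standard (compare [Ki]). Let $\lambda_n$ be step functions obtained by sampling $\lambda$ on finer and finer partitions. Let $U_n$ be their propagators, and let $\psi_n(t)=U_n(t,s)\Phi$ with $\Phi\in Q$.

By (A.1), a jump $\Delta\lambda$ multiplies the energy $q_{\lambda_n}(\psi_n)$ by at most $1+|\Delta\lambda|/\min\lambda$. So the $\psi_n$ are uniformly bounded in $Q$. Moreover,

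$$\frac d{dt}\langle\psi_n,\psi_{n'}\rangle=i(\lambda_n-\lambda_{n'})\langle\psi_n,V\psi_{n'}\rangle .$$

Hence $U_n(t,s)$ converges strongly, uniformly in $t,s$ and for both time orders, to a unitary propagator $U(t,s)$.

The limit $\psi(t)=U(t,s)\Phi$ is bounded and weakly continuous in $Q$. It satisfies $\frac d{dt}\langle\psi(t),\Phi'\rangle=i\langle\psi(t),H(t)\Phi'\rangle$ in the form sense, for $\Phi'\in Q$. For $y$ as in (a), it follows that $\frac d{dt}\langle\psi,y\rangle=-i\langle\psi,g\rangle$, which is (3.1). Property (b) holds for $U_n$ by (F1) and survives strong limits.

*Zeros of the coupling.* Where $\lambda$ vanishes identically, $U$ is the free evolution. Up to time reflection, it remains to treat the case where $\lambda(t_0)=0$ and $\lambda$ is positive and nondecreasing on $(t_0,t_1]$.

For $\Phi\in D(H_0)\cap D(V)$, (3.1) with constant $y$ gives

$$\|U(s,s')\Phi-\Phi\|\le|s-s'|\,(\|H_0\Phi\|+\lambda_0\|V\Phi\|).$$

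So $U(t_1,s)$ converges strongly as $s\downarrow t_0$.

For the adjoint, let $\psi(s)=U(s,t_1)\Phi$ with $\Phi\in Q$. Apply (A.2) to the step approximations and then use (A.1). This shows that $\langle\psi(s),H_0\psi(s)\rangle$ stays bounded as $s\downarrow t_0$. Let $P_M$ be the spectral projection of $H_0$ for $[0,M]$. Then $\|(1-P_M)\psi(s)\|^2\le C/M$. Since $H_0P_M$ and $VP_M$ are bounded, $P_M\psi(s)$ is Lipschitz in $s$. Hence $\psi(s)$ converges too.

The limit $U(t_1,t_0)$ is therefore unitary, and (a) and (b) extend to $t_0$ by continuity. ∎

## Appendix B. Bounds for the short history

*Proof of Proposition 5.4.* We work in Fock space, with the characteristic function of $[-20T,20T]$ as cutoff. Let $K,\Omega,W$ refer to this cutoff and to the coupling $\bar\lambda$. All three are invariant under $\Theta$. By Corollary 4.4,

$$\|X\Omega\|=\|X\Omega_{\bar\lambda}\|+O(\epsilon^\infty) \tag{B.1}$$

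for any uniformly bounded family $X$ within $O(\epsilon^\infty)$ of $\mathcal A_{10T}$.

Put $b=\tilde\lambda/\bar\lambda-1$. Up to a scalar, the Hamiltonian of the short history is $K+b(u)W$. Let $\tilde U(u)$ be its evolution, normalized to $e^{-iuK}$ for $u\le-2T$. For $|u|,|x|\le T$,

$$\tilde\tau_u\sigma_x(A)=\tilde U(u)^*\sigma_x(A)\tilde U(u)\in\mathcal A_{7T}.$$

With $\mathsf A_{F'}(u)=\int F'(u,x)\sigma_x(A)\,dx$, we obtain

$$Y(F')\Omega=\int\tilde U(u)^*\,\mathsf A_{F'}(u)\,\tilde U(u)\Omega\,du+O(\epsilon^\infty). \tag{B.2}$$

Write $b=b_1+b_2$, where $b_1(u)=\bar\lambda^{-1}\dot\lambda(t)\,T\vartheta(u/T)$ is odd. Both terms are supported in $[-2T,2T]$. By (5.2), $b_1=O(\eta T)$ and $b_2=O(\eta^2T^2)$, together with all their derivatives.

*Function spaces.* Since $W$ is only bounded as a form, we use smoothness in time to gain regularity in energy. Let $\mathcal F_\pm$ be the spaces with norms $\|(K+1)^{\pm1/2}\cdot\|$. Let $\mathcal B$ be the space of smooth $\mathcal F_+$-valued functions on $\mathbb R$ with all derivatives bounded. Let $\mathcal L$ be the space of smooth $\mathcal F_-$-valued functions with all derivatives integrable. Estimates in these spaces refer to each of their seminorms. For $g\in\mathcal L$ define

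$$(G^\pm g)(u)=-i\int_{\pm\infty}^ue^{-i(u-u')K}g(u')\,du',\qquad Jg=\int e^{iuK}g(u)\,du .$$

The operators $G^\pm$ commute with $\partial_u$, and

$$(K+1)G^\pm g=G^\pm(i\dot g+g)-g,\qquad(K+1)Jg=J(i\dot g+g).$$

So $G^\pm:\mathcal L\to\mathcal B$ and $J:\mathcal L\to\mathcal F$ are continuous, uniformly in all parameters. By Proposition 4.1, as maps $\mathcal B\to\mathcal L$,

$$bW=O(\beta),\qquad b_1W=O(\beta),\qquad b_2W=O(\beta^2),\qquad\mathsf A_{F'}=O(1).$$

*The expansion.* Suppose that $y\in\mathcal B$ satisfies $(i\partial_u-K-bW)y=g+g'$, where $g$ is continuous with values in $\mathcal F$ and $g'=O(\beta^2)$ in $\mathcal L$. We claim that, uniformly in $u$ and $u'$,

$$\tilde U(u)^*y(u)-\tilde U(u')^*y(u')=-i\int_{u'}^u\tilde U(u'')^*g(u'')\,du''+O(\beta^2). \tag{B.3}$$

Indeed, $\eta T^{3/2}\to0$, so $(K+bW+1)^{-1}$ and its $u$-derivative are uniformly bounded from $\mathcal F_-$ to $\mathcal F_+$. Put $y'=(K+bW+1)^{-1}g'$. Then

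$$(i\partial_u-K-bW)(y+y')=g+(i\partial_u+1)y' .$$

The right hand side has values in $\mathcal F$, so $y+y'$ lies in the operator domain and (3.1) applies. The function $y'$ is $O(\beta^2)$ uniformly, and $(i\partial_u+1)y'$ is $O(\beta^2)$ in $L^1(\mathbb R;\mathcal F)$. This proves (B.3).

We use (B.3) twice. First take $y=\Omega+G^-(bW\Omega)$, for which $g=0$ and $g'=-bWG^-(bW\Omega)$. This gives

$$\tilde U(u)\Omega=\Omega+G^-(bW\Omega)(u)+O(\beta^2).$$

Next, let $g$ be an $\mathcal F$-valued Schwartz function which is $O(1)$ in $\mathcal L$. Take $y=G^+g+G^+(bWG^+g)$, for which $g'=-bWG^+(bWG^+g)$. Letting $u\to\infty$ and $u'\to-\infty$ gives

$$\int\tilde U(u)^*g(u)\,du=Jg+J(bWG^+g)+O(\beta^2).$$

Insert both formulas in (B.2), and use $J(\mathsf A_{F'}\Omega)=A_{\bar\lambda}(F')\Omega+O(\epsilon^\infty)$. We obtain

$$Y(F')\Omega=A_{\bar\lambda}(F')\Omega+\Xi(F')+O(\beta^2), \tag{B.4}$$

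where

$$\Xi(F')=J\big(\mathsf A_{F'}\,G^-(b_1W\Omega)+b_1W\,G^+(\mathsf A_{F'}\Omega)\big)=O(\beta).$$

Together with (B.1), this proves the first estimate of the proposition.

By (B.1) we also have $A_{\bar\lambda}(F^\flat)\Omega=O(\epsilon^\infty)$. Writing $Y=Y(F^\flat)$ and $\Xi=\Xi(F^\flat)$, we get from (B.4)

$$Y\Omega=\Xi+O(\beta^2). \tag{B.5}$$

*Energy.* Take $\kappa\in C_c^\infty(\Delta)$ equal to one on a $\delta$-neighbourhood of the projection of $\operatorname{supp}\hat F$ on the energy axis. The Fourier transform of $b_1$ is $O(\eta)\,T^2\hat\vartheta(TE)$. Hence, up to $O(\epsilon^\infty)$ in Schwartz space, $b_1$ has frequencies in $[-\delta,\delta]$.

The operators $G^\pm$ are convolutions and do not enlarge frequency supports. So, up to $O(\epsilon^\infty)$ in $\mathcal L$, the argument of $J$ in $\Xi$ has its frequencies where $\kappa=1$. Since $\kappa(K)Jg=J(\kappa(i\partial_u)g)$, we conclude that $(1-\kappa(K))\Xi=O(\epsilon^\infty)$.

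Write $\kappa(E)=\int\kappa_1(u)e^{iEu}du$. By (B.5), the operator $Y-\int\kappa_1(u)\alpha^{\bar\lambda}_u(Y)\,du$ maps $\Omega$ to a vector of norm $O(\beta^2)$. Applying (B.1) to it, we find

$$\|(1-\kappa(H_{\bar\lambda}))\tilde r\|\le C\beta^2 .$$

The vector $\tilde r$ has momentum in $I'$, because $\tilde\tau_u$ commutes with $\sigma_x$. The rectangle $\Delta\times I'$ meets the spectrum only in the mass shell, so $\kappa(H_{\bar\lambda})\tilde r$ is a one-particle vector. Thus $\|(1-\Pi_1)\tilde r\|\le C\beta^2$.

*Reality.* Put $g^\Theta(u)=\Theta g(-u)$. Then

$$\Theta Jg=Jg^\Theta,\qquad(G^\pm g)^\Theta=G^\mp g^\Theta .$$

As $\hat F^\flat$ is imaginary, $\Theta\mathsf A_{F^\flat}(-u)\Theta=-\mathsf A_{F^\flat}(u)$. As $b_1$ is odd, the two signs cancel. So $\Theta\Xi$ is obtained from $\Xi$ by exchanging $G^+$ and $G^-$.

Now $(G^--G^+)g=-ie^{-iuK}Jg$. To obtain $\Theta\Xi-\Xi=O(\epsilon^\infty)$, it is therefore enough to show that $(K+1)^nJg=O(\epsilon^\infty)$ for every $n$, in the following two cases.

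- For $g=b_1W\Omega$ we have $Jg=\hat b_1(K)W\Omega$. The claim follows from $\hat b_1(0)=0$, the gap in (2.1), and the rapid decrease of $\hat\vartheta$.
- For $g=\mathsf A_{F^\flat}\Omega$ we know that $Jg=O(\epsilon^\infty)$, while $(K+1)^{2n}Jg=O(1)$ by integration by parts. The claim follows from the Schwarz inequality.

By (B.5), $(\Theta Y\Theta-Y)\Omega=O(\beta^2)$. A last use of (B.1) gives $\|\Theta\tilde r-\tilde r\|\le C\beta^2$. ∎
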